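\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Peakon resolution beyond wave breaking]{Peakon resolution beyond wave breaking in the $b$-family of the Camassa--Holm equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution for the $b$-family of Camassa--Holm equations with $1<b<3$, a range in which only the case $b=2$ is integrable. The initial data are arbitrary rapidly decaying Lipschitz functions. They need not be small, their momentum may change sign, and the solutions are continued dissipatively past wave breaking. Every such solution splits into a finite or countable train of peakons and antipeakons with distinct speeds. The error decays faster than any power of $t$ in each region $|x|\geq\varepsilon t$, and it vanishes in $H^1(\R)$ in time average. We also prove that the peakon, although spectrally unstable, is nonlinearly stable in $L^\infty(\R)$ under rapidly decaying Lipschitz perturbations of any sign. The proofs use a monotonicity formula along characteristics in place of the missing conserved energies.
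\end{abstract}

\section{Introduction}

The $b$-family of Camassa--Holm equations ($b$-CH),
\begin{equation}\label{bCH}
u_t-u_{xxt}+(b+1)uu_x=bu_xu_{xx}+uu_{xxx},
\end{equation}
has two integrable members: the Camassa--Holm (CH) equation for $b=2$ \cite{CH} and the Degasperis--Procesi (DP) equation for $b=3$ \cite{DP,DHH}. With $\phi(x)=e^{-|x|}$, its weak form is
\begin{equation}\label{weak}
u_t+uu_x+P_x=0,\qquad P:=\frac14\,\phi\ast\left[bu^2+(3-b)u_x^2\right].
\end{equation}
For every $b$, equation \eqref{weak} has the travelling waves $c\phi(x-ct)$, called peakons if $c>0$ and antipeakons if $c<0$.

Holm and Staley \cite{HS1,HS2} observed numerically that for $b>1$ the peakons are stable and localized data break up into peakon trains, whether or not the equation is integrable. Further computations are reported in \cite{CPKL}. The published proofs concern the two integrable cases. Orbital stability was obtained from conserved energies in \cite{CS} for $b=2$ and in \cite{LL} for $b=3$. Molinet proved asymptotic stability for these two equations when the momentum $m=u-u_{xx}$ is nonnegative \cite{M1,M2}, and for $b=2$ when it is negative on the left and positive on the right \cite{M3}. These sign conditions exclude wave breaking. Resolution into peakons for conservative solutions of the CH equation was proved in \cite{ET} by inverse spectral theory. For other values of $b$, the closest result known to us is the rigidity theorem of \cite{M2} for uniformly localized solutions with $m\geq0$. Orbital stability for $b\neq2,3$ is listed as an open project in \cite{Laf}. Recent results on asymptotic stability \cite{CLLW,WLW} deal with smooth solitary waves.

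The linearized theory points in the opposite direction. Natali and Pelinovsky \cite{NP} showed that perturbations of the CH peakon in $H^1(\R)\cap W^{1,\infty}(\R)$ can steepen and break. Lafortune and Pelinovsky \cite{LP} proved that the peakon is spectrally and linearly unstable in $L^2(\R)$ for every $b$. This leaves open what becomes of such perturbations, and more generally of solutions that break, when no coercive conserved quantity is available. {\em The purpose of this paper is to prove the Holm--Staley picture for all $1<b<3$ and all rapidly decaying Lipschitz data, with no restriction on their size or on the sign of their momentum.}

The main tool is the function
\begin{equation}\label{Zformal}
Z_-(t,x)=\int_{-\infty}^x\left(1-e^{x'-x}\right)^{b-1}m(t,x')\,dx'.
\end{equation}
We show that it decreases along every characteristic, and that its dissipation controls the distance of $u$ from a multiple of $e^{x'}$ on $(-\infty,x)$. The mirror image of $Z_-$ does the same on $(x,\infty)$. Hence every characteristic ends up on the crest of a peakon, on that of an antipeakon, or in still water. The weight in \eqref{Zformal} appears in the linear theory, in the construction of adjoint zero modes in \cite[Appendix A]{LP}, and in the first integral of the two-peakon system \cite{DHH,HS2}. For $b=2$ the formula reduces to a known convolution inequality \cite{Br}. For $b\neq2$ it seems to be new.

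A peakon need not stay on one characteristic, because it may keep handing its momentum to particles ahead of it. Following the idea of \cite{M1,M2} to work at the right edge of the momentum, we construct the peakons one at a time, starting with the fastest. We show that each peakon leaves an almost momentum-free wake, and that the next one forms at the rear of this wake.

Section \ref{sec2} introduces dissipative solutions, derives uniform bounds, and ends with the main results. Section \ref{sec3} proves the monotonicity formula. Section \ref{sec4} constructs the peakons, and Section \ref{sec5} completes the proofs. Existence of dissipative solutions is shown in Appendix \ref{AppA}.

\section{Nonlinear evolution}\label{sec2}

Throughout the paper,
$$
1<b<3,\qquad \kappa:=\frac{b-1}{2}\in(0,1),\qquad p:=\frac1\kappa\in(1,\infty).
$$
A function of $t$ is {\em negligible}, written $O(t^{-\infty})$, if it is $O(t^{-N})$ as $t\to\infty$ for every $N$. The same term is used for sequences. The initial data $u_0\in W^{1,\infty}(\R)$ satisfy
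\begin{equation}\label{data}
|u_0|+|u_0'|\leq\omega,\qquad\mbox{where $\omega$ is bounded and }\omega(x)=O(|x|^{-\infty}).
\end{equation}

As for the CH equation \cite{XZ,BC,HR}, solutions are continued past wave breaking by a one-sided bound on the slope.

\begin{definition}\label{def-diss}
A {\em dissipative solution} is a continuous function $u$ on $[0,\infty)\times\R$ with $u(0,\cdot)=u_0$ such that, on every strip $(0,T)\times\R$, $u$ is bounded, $u_x$ is bounded from above,
$\sup_a\int_0^T\int_a^{a+1}u_x^2\,dx\,dt<\infty$, and \eqref{weak} holds in the sense of distributions.
\end{definition}

A dissipative solution exists for every $u_0$ satisfying \eqref{data}; see Appendix \ref{AppA}. Our results hold for every dissipative solution, so uniqueness is not needed.

We work with the potentials
\begin{equation}\label{UM}
U:=\int_{-\infty}^xu_0\,dx'-\int_0^t\Big(\frac{u^2}{2}+P\Big)dt',\qquad M:=U-u_x,\qquad W_\pm:=U\pm u.
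\end{equation}
Since $P\geq0$, the continuous function $U$ is nonincreasing in $t$. Moreover, $U_x=u$, $M_x=m$, and
\begin{equation}\label{W}
W_\pm(t,x)=\int_0^\infty e^{-r}M(t,x\pm r)\,dr.
\end{equation}
For a peakon of speed $c$, $M$ is a step of height $2c$. The initial function $M_0$ tends to $0$ at $-\infty$ and to $\ell_0:=\int_\R u_0\,dx$ at $+\infty$. The symmetry $u(t,x)\mapsto-u(t,-x)$ preserves Definition \ref{def-diss} and reflects $U$ and $M$, up to a constant.

Differentiating \eqref{weak} in $x$ gives
\begin{equation}\label{Meq}
M_t+(uM)_x=Uu_x-\kappa u^2-(1-\kappa)u_x^2.
\end{equation}
Let $\lambda(t)$ be a Lipschitz function, and put
\begin{equation}\label{nE}
n:=M-\lambda,\qquad\sigma:=U-\lambda,\qquad E:=\sigma^2-u^2-p\lambda'.
\end{equation}
Then $u_x=\sigma-n$ and $E_x=2un$. Since $M$ and $u_x$ are locally in $L^2$, the commutator lemma of \cite[Lemma II.1]{DL} applies: for a mollifier $\rho_\delta$ in $x$, we have $(u\,\rho_\delta\ast M)_x-\rho_\delta\ast(uM)_x\to0$ in $L^1_{\rm loc}$. Hence
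\begin{equation}\label{ren}
\Phi(n)_t+(u\Phi(n))_x=u_x\Phi(n)+\Phi'(n)\left[\kappa(u_x^2-u^2)-\lambda'\right]
\end{equation}
for every $\Phi\in C^1$ whose derivative is bounded on the range of $n$. This can be integrated between any two times at which $u(t,\cdot)\in W^{1,1}_{\rm loc}$, including $t=0$. We shall use the convex $C^1$ function $\Phi_R$ that equals $|n|^p$ for $n\leq R$ and is affine for $n\geq R$. For $n\geq0$ it satisfies
\begin{equation}\label{PhiR}
\kappa n\Phi_R'\leq\Phi_R\leq n\Phi_R'.
\end{equation}

\begin{lemma}\label{lem-bounds}
We have $M\geq\operatorname{ess\,inf}M_0$. There is a constant $C$ depending only on $b$ and $\omega$ such that, for all $t\geq0$ and $a\in\R$,
$$
|U|+|u|\leq C,\qquad u_x\leq C,\qquad\|M(t,\cdot)\|_{L^p(a,a+1)}\leq C.
$$
In particular, $u$ is uniformly H\"older continuous in $x$ with exponent $1-\kappa$.
\end{lemma}

\begin{proof}
Let $\mu:=\operatorname{ess\,inf}M_0$ and $h(t):=(\mu-\operatorname{ess\,inf}M(t,\cdot))_+$, which is bounded on $[0,T]$. We have $u^2-u_x^2=(W_+-M)(M-W_-)$, and the two factors add up to $2u$. If they have the same sign, then \eqref{W} shows that their product is at most $2|u|(M-\operatorname{ess\,inf}M)$. Thus $\kappa(u_x^2-u^2)\geq-C_Th$ wherever $M<\mu$.

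Take $\lambda:=\mu-C_T\int_0^th$ and $\Phi(n)=\min(n,0)^2$. The right side of \eqref{ren} is then at most $u_x\Phi$. Gronwall's lemma with the weight $e^{-|x|}$ gives $M\geq\lambda$. So $h\leq C_T\int_0^th$, and $h=0$. Now $U\pm u\geq\mu$ by \eqref{W}, while $U\leq\sup U(0,\cdot)$. This bounds $U$ and $u$, and it bounds $u_x=U-M$ from above.

Next take $\lambda$ to be a negative constant such that $n>0$ and $\kappa\sigma/2\geq\|u\|_{L^\infty}+1$. Let $\Phi=\Phi_R$ with $R\geq2\sup\sigma$. Where $n\geq2\sigma$, inequalities \eqref{PhiR} bound the right side of \eqref{ren} by
$$
(n-\sigma)\left[\kappa(n-\sigma)\Phi_R'-\Phi_R\right]\leq-\kappa\sigma(n-\sigma)\Phi_R'\leq-\frac{\kappa\sigma}{2}\Phi_R.
$$
Elsewhere it is bounded independently of $R$. Hence $I:=\int e^{-|x-a|}\Phi_R(n)\,dx$ satisfies $I'\leq-I+C$. Letting $R\to\infty$ gives the $L^p$ bound for almost every $t$, and then for every $t$ by the continuity of $u$.
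\end{proof}

A {\em characteristic} is a solution of $q'=u(t,q)$. Since $u_x\leq C$, characteristics are unique forward in time and do not cross, although they may merge. Equations \eqref{Meq} and \eqref{ren} can be integrated over regions bounded by characteristics, with no boundary terms. Indeed, for $F\in L^2_{\rm loc}$, the error made by a linear cutoff on $(q,q+\delta)$ is at most
$$
\frac1\delta\int_q^{q+\delta}|u-u(t,q)||F|\,dx\leq\|u_x\|_{L^2(q,q+\delta)}\|F\|_{L^2(q,q+\delta)},
$$
which tends to zero in $L^1_{\rm loc}(dt)$.

\begin{lemma}\label{lem-Lp}
Let $J(t)$ be an interval whose finite endpoints are characteristics. Let $w\geq0$ be a Lipschitz weight that decays exponentially, together with its derivatives, at the infinite ends of $J$. Then
\begin{equation}\label{Lp}
\frac{d}{dt}\int_Jw|n|^p\,dx\leq\int_J(w_t+uw_x-\sigma w)|n|^p\,dx+\int_Jw|n|^{p-1}|E|\,dx.
\end{equation}
\end{lemma}

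\begin{proof}
For $\Phi=\Phi_R$, the right side of \eqref{ren} equals
$$
n(\kappa n\Phi_R'-\Phi_R)+\sigma(\Phi_R-2\kappa n\Phi_R')+\kappa\Phi_R'E.
$$
The first term vanishes for $n\leq R$ and is nonpositive for $n>R$. The other two converge to $-\sigma|n|^p+|n|^{p-2}nE$ by dominated convergence.
\end{proof}

Inequalities such as \eqref{Lp} are understood in integrated form. In particular, the quantity being estimated has no upward jumps.

Finally, $U_t+\frac12U_x^2\leq0$. Integration along a straight line gives
\begin{equation}\label{HJ}
U(t,x)\leq U(t_0,x_0)+\frac{(x-x_0)^2}{2(t-t_0)},\qquad t>t_0.
\end{equation}
It follows that $U\geq\ell_*$ everywhere, where
$$
\ell_*:=\lim_{t\to\infty}U(t,0).
$$

We can now state the main results. They use the following norm, which is equivalent to the $H^1(\R)$ norm:
$$
\|f\|_b^2:=\frac12\int_\R\left[(b+1)f^2+(3-b)f_x^2\right]dx.
$$

\begin{theorem}\label{main}
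Let $1<b<3$, and let $u$ be a dissipative solution with initial data satisfying \eqref{data}. There exists an empty, finite, or countable family of pairwise distinct nonzero speeds $c_j$ with $\sum|c_j|<\infty$, and there exist shifts $y_j$, with the following properties. For $\varepsilon>0$ different from all $|c_j|$, let
$$
u_\varepsilon(t,x):=\sum_{|c_j|>\varepsilon}c_j\phi(x-c_jt-y_j).
$$
Then
\begin{equation}\label{res1}
\sup_{|x|\geq\varepsilon t}|u(t,x)-u_\varepsilon(t,x)|=O(t^{-\infty})
\end{equation}
and
\begin{equation}\label{res2}
\lim_{T\to\infty}\frac1T\int_0^T\|u(t,\cdot)-u_\varepsilon(t,\cdot)\|_b^2\,dt=2\sum_{|c_j|<\varepsilon}c_j^2.
\end{equation}
The train contains a peakon if $\int_a^\infty u_0\,dx>0$ for some $a$. It contains an antipeakon if $\int_{-\infty}^au_0\,dx<0$ for some $a$.
\end{theorem}

The right side of \eqref{res2} tends to zero with $\varepsilon$. Thus, on time average, nothing besides the peakons and antipeakons is left anywhere on the line.

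\begin{theorem}\label{stab}
Let $1<b<3$, let $\omega$ be as in \eqref{data}, and let $\delta>0$. There is $\varepsilon_0>0$ such that every dissipative solution with $|u_0-\phi|+|u_0'-\phi'|\leq\varepsilon_0\omega$ satisfies
$$
\sup_{t\geq0}\ \inf_{a\in\R}\|u(t,\cdot)-\phi(\cdot-a)\|_{L^\infty(\R)}\leq\delta.
$$
The largest speed $c_1$ in Theorem \ref{main} satisfies $|c_1-1|\leq\delta$, and $\sum_{j\neq1}|c_j|\leq\delta$.
\end{theorem}

\begin{remark}
Theorem \ref{stab} covers perturbations that steepen and break, as in \cite{NP}. Together with \eqref{res1}, it shows that the instability of \cite{LP} does not destroy the peakon: a peakon of nearby speed always survives.
\end{remark}

\begin{remark}
We do not treat $b\geq3$ or slowly decaying data. In the region $x=o(t)$, we prove convergence in the averaged sense \eqref{res2}, and not for every sequence of times.
\end{remark}

\section{Monotonicity along characteristics}\label{sec3}

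Let $g(r):=(b-1)e^{-r}(1-e^{-r})^{b-2}$, which is a probability density on $(0,\infty)$. Define
\begin{align*}
Z_\pm(t,x)&:=\int_0^\infty g(r)M(t,x\pm r)\,dr,\\
Q_\pm(t,x)&:=\int_0^\infty g(r)(u\pm u_x)^2(t,x\pm r)\,dr.
\end{align*}
Integration by parts shows that $Z_-$ agrees with \eqref{Zformal} for smooth decaying solutions. Near $r=0$ we have $g\sim(b-1)r^{2\kappa-1}$, and the exponent conjugate to $p$ is $p'=1/(1-\kappa)$. Hence $g$, extended by zero, satisfies $\|g(\cdot+\delta)-g\|_{L^{p'}}\leq C\delta^\kappa$. By Lemma \ref{lem-bounds} and the exponential decay of $g$ and $g'$,
\begin{equation}\label{ZHolder}
|Z_\pm|\leq C,\qquad|Z_\pm(t,x)-Z_\pm(t,x')|\leq C|x-x'|^\kappa.
\end{equation}
We also have
\begin{equation}\label{ZW}
|Z_\pm-W_\pm|\leq CQ_\pm^{1/2}.
\end{equation}
To see this, put $B:=u-u_x=\partial_xW_-=M-W_-$. Then
$$
Z_-(x)-W_-(x)=\int_0^\infty\Big(g(r)-\int_r^\infty g\Big)B(x-r)\,dr.
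$$
The Cauchy--Schwarz inequality applies because $e^{-2r}/g(r)$ is integrable for $b<3$.

\begin{theorem}\label{mono}
Let $\gamma:=\min\{1-\kappa,\ \kappa^2/(1-\kappa)\}>0$. For every characteristic $q$ and all $t_1<t_2$,
\begin{equation}\label{monoeq}
Z_\pm(t_2,q(t_2))+\gamma\int_{t_1}^{t_2}Q_\pm(t,q(t))\,dt\leq Z_\pm(t_1,q(t_1)).
\end{equation}
\end{theorem}

\begin{proof}
By symmetry it suffices to treat $Z_-$. Use the coordinate $y=x-q(t)$ and put $\bar u:=u(t,q(t))$. For $\delta>0$ and $y\leq0$, let
$$
\zeta:=e^{y-\delta},\qquad\theta(y):=g(\delta-y)=(b-1)\zeta(1-\zeta)^{b-2},\qquad Z_\delta:=\int\theta M\,dy.
$$
All integrals in this proof are over $y<0$. We test \eqref{Meq} with $\theta$ and integrate by parts in the term $\theta'(u-\bar u)U$. There is no boundary term, since $u=\bar u$ at $y=0$. The result is
\begin{align*}
Z_\delta'&=-\int\theta'(u-\bar u)u_y-\int\theta\left[(u-\bar u)u+\kappa u^2+(1-\kappa)u_y^2\right]\\
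&=\int B\left[(\theta'-\theta)(u-\bar u)-(b-2)\theta u-(1-\kappa)\theta B\right].
\end{align*}
The second equality is checked by substituting $B=u-u_y$ and using $\int\theta'(u-\bar u)u=-\int\theta(2u-\bar u)u_y$. Since $\theta'-\theta=-(b-2)\theta\zeta/(1-\zeta)$, we obtain
\begin{equation}\label{Zdelta}
Z_\delta'=-(1-\kappa)\|B\|^2-(2\kappa-1)\langle f,B\rangle,\qquad f:=\frac{u-\bar u\zeta}{1-\zeta},
\end{equation}
where the norm and the inner product are those of $L^2(\theta\,dy)$.

Let $v:=u-\bar u\zeta$ and $h:=\theta/(1-\zeta)$. Then $B=v-v_y$, and
$$
h+\frac{h'}{2}=\frac{3-b\zeta}{2(1-\zeta)^2}\,\theta\geq\frac{(1-\kappa)\theta}{(1-\zeta)^2}.
$$
Therefore
$$
\langle f,B\rangle=\int hv(v-v_y)\geq(1-\kappa)\|f\|^2-\eta,\qquad\eta:=\frac12h(0)v(0)^2=O(\delta^{b-1}).
$$
Combining this with
$$
\langle f,B\rangle\leq\frac{1-\kappa}{2}\|f\|^2+\frac{\|B\|^2}{2(1-\kappa)}
$$
gives
$$
-\eta\leq\langle f,B\rangle\leq\frac{\|B\|^2}{1-\kappa}+\eta.
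$$
In \eqref{Zdelta} we use the lower bound if $\kappa\geq\frac12$ and the upper bound if $\kappa<\frac12$. Since $(1-\kappa)^2+2\kappa-1=\kappa^2$, in both cases $Z_\delta'\leq-\gamma\|B\|^2+\eta$. Now integrate in time, let $\delta\to0$, and apply Fatou's lemma.
\end{proof}

\begin{remark}
The constant $\gamma$ vanishes at $b=1$, which is the stability threshold found numerically in \cite{HS1,HS2}.
\end{remark}

\begin{definition}
A Lipschitz curve $X:[t_0,\infty)\to\R$ is an {\em almost characteristic} if $X'-u(t,X)$ is negligible.
\end{definition}

Let $q$ be the characteristic issued from $(t,X(t))$. The bound $u_x\leq C$ and Gronwall's lemma show that, for each fixed $K$,
\begin{equation}\label{shadow}
|X-q|=O(t^{-\infty})\quad\mbox{on }[t,t+K\log t].
\end{equation}

\begin{lemma}\label{lem-limit}
Along an almost characteristic $X$, the limits $\ell_\pm:=\lim Z_\pm(t,X(t))$ exist, and $\ell_\pm\geq\ell_*$. With $c:=(\ell_+-\ell_-)/2$, we have $X'\to c$ and, locally uniformly in $y$,
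$$
u(t,X(t)+y)\to c\phi(y),\qquad U(t,X(t)+y)\to\ell_-+c\int_{-\infty}^y\phi.
$$
\end{lemma}

\begin{proof}
By \eqref{ZHolder}, \eqref{monoeq}, and \eqref{shadow}, the bounded functions $Z_\pm(t,X(t))$ are nonincreasing up to negligible errors. So they converge, and $\int_t^{t+1}Q_\pm(t',q(t'))\,dt'\to0$ for the characteristic $q$ in \eqref{shadow}.

Fix $\delta>0$. Every late time interval of length $\delta$ contains a time at which $Q_++Q_-=o(1)$ at $q$. At such a time, $W_\pm(q)=\ell_\pm+o(1)$ by \eqref{ZW}. Also $u\pm u_x$ is small in $L^1_{\rm loc}$ on the half-line $\pm(x-q)\geq0$. This gives the stated limits along these times. Since $U$ is monotone in $t$ and Lipschitz in $x$, and $\delta$ is arbitrary, the limit of $U$ holds along all times. The limit of $u=U_x$ follows from the uniform H\"older bound. Finally, $U\geq\ell_*$ gives $\ell_\pm\geq\ell_*$.
\end{proof}

In particular, $Z_\pm\geq\ell_*$ everywhere. An almost characteristic with $c>0$ will be called a {\em front} with speed $c$, forward level $\ell_+$, and rear level $\ell_-$.

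\section{Formation of peakons}\label{sec4}

We treat two situations together. In each of them we fix a level $\ell$, a function $\lambda(t)\to\ell$, and characteristics $z_k$ issued at times $t_k$, for all large integers $k$.

\begin{itemize}
\item[(A)] $Y$ is a front with speed $c$ and rear level $\ell$. The function $\lambda$ solves
\begin{equation}\label{Ric}
\lambda'=\kappa\big(\lambda-W_-(t,Y)\big)\big(\lambda-W_+(t,Y)\big)
\end{equation}
and equals $\ell$ at some large time. Since $W_-(t,Y)\to\ell$ and $W_+(t,Y)\to\ell+2c$, we have $\lambda\to\ell$ and $\beta:=W_+(t,Y)-\lambda\to2c$. We take $t_k:=k$ and $z_k(k):=Y(k)-2$.
\item[(B)] There is no front ahead. We put $Y:=+\infty$, $\beta:=0$, $\lambda:=\ell:=\ell_0$, $t_k:=0$, and $z_k(0):=k$.
\end{itemize}

We use the notation \eqref{nE} with this $\lambda$. In case (A), equation \eqref{Ric} says that $E(t,Y)=0$, so
\begin{equation}\label{Eint}
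E(t,x)=-2\int_x^{Y}un\,dx'.
\end{equation}
Constants may depend on the front $Y$. In case (B) they depend only on $b$ and $\omega$.

\subsection{The wake of a front}

\begin{lemma}\label{lem-wake}
In case (A), the norms $\|n\|_{L^p(Y-L,Y-1/L)}$ and $\|n\|_{L^1(Y-L,Y)}$ are negligible for every $L>1$.
\end{lemma}

\begin{proof}
Fix $K$, and let $q$ be the characteristic issued from $Y$ at time $t-K\log t$. Up to time $t$, $|q-Y|$ is negligible. Put $r:=q-x$ and $w:=\chi(r)e^{-\Lambda r}$. Here $\Lambda\geq1$, and $\chi$ is a nonincreasing cutoff equal to $1$ on $[0,L+1]$ and to $0$ on $[L+2,\infty)$. On the support of $w$, Lemma \ref{lem-limit} gives
$$
q'-u=c(1-e^{-r})+o(1),\qquad\sigma=ce^{-r}+o(1).
$$
Hence $w_t+uw_x-\sigma w\leq-(c-o(1))w$.

By \eqref{Eint}, $|E|\leq C\int_0^r|n|\,dr'+O(t^{-\infty})$. Since $w(r)\leq e^{-\Lambda(r-r')}w(r')$ for $r'<r$, Young's convolution inequality gives
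$$
\|w^{1/p}E\|_{L^p}\leq\frac{C}{\Lambda}\|w^{1/p}n\|_{L^p}+O(t^{-\infty}).
$$
Fix $\Lambda$ large. By \eqref{Lp}, the bounded quantity $I:=\int_{x<q}w|n|^p$ satisfies $I'\leq-\frac c2I+O(t^{-\infty})$. Thus $I(t)=O(t^{-cK/2})$. The interval between $q$ and $Y$ contributes negligibly to the $L^1$ norm, by Lemma \ref{lem-bounds}. Since $K$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Persistence of the wake}

In case (A), let $r_k:=Y-z_k$. By Lemma \ref{lem-limit}, for every $L$ and all large $t$ we have $r_k'\geq c/2$ whenever $2\leq r_k\leq L$. Hence, for large $k$,
\begin{equation}\label{rk1}
r_k(t)\geq\min\Big\{L,\ 2+\frac c2(t-k)\Big\}.
\end{equation}
In both cases $z_k\leq z_{k+1}$, and $z_{k+1}-z_k\leq C$ at time $t_{k+1}$. Define
\begin{gather*}
\alpha_k(t):=\lambda(t)-W_-(t,z_k(t)),\qquad S_k(t):=\int_{t_k}^t|\alpha_k|\,dt',\\
\cN_k(t):=\|n\|_{L^p(z_k,Y-1)}+\|n\|_{L^1(Y-1,Y)},
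\end{gather*}
where the last term is absent in case (B). By \eqref{W}, for $z_k\leq x\leq Y$,
\begin{equation}\label{gapW}
W_--\lambda=-\alpha_ke^{z_k-x}+O(\cN_k),\qquad W_+-\lambda=\beta e^{x-Y}+O(\cN_k).
\end{equation}
The half-sum of these two expressions is $\sigma$, and their half-difference is $u$.

The next lemma says that $\cN_k$ remains negligible until $z_k$ has been displaced by much more than $\log k$.

\begin{lemma}\label{lem-gap}
There is a nondecreasing sequence $K_k\to\infty$, with $1\leq K_k\leq\log k$, that has the following property. Put $s_k:=K_k\log k$, and let $T_k$ be the first time at which $S_k=s_k$ or $t=k^3$. Then
$$
e^{Cs_k}\sup_{[t_k,T_k]}\cN_k\quad\mbox{is negligible in $k$ for every $C$.}
$$
\end{lemma}

\begin{proof}
It suffices to find a negligible sequence $\varepsilon_k'>0$ such that
\begin{equation}\label{boot}
\cN_k(t)\leq\varepsilon_k'e^{CS_k(t)}
\end{equation}
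for $t\leq k^3$, as long as the right side is below $k^{-8}$. One can then take $K_k\to\infty$ with $K_k^2\leq\log(1/\varepsilon_k')/\log k$.

In case (B) we have $E=(W_+-\lambda)(W_--\lambda)$, and $W_+-\lambda$ is the average \eqref{W} of $n$ over the right half-line. Apply \eqref{Lp} on $(z_k,\infty)$ with $w=e^{-\delta x}$, and let $\delta\to0$. This first gives
\begin{equation}\label{crude}
\cN_k(t)\leq e^{Ct}\cN_k(0).
\end{equation}
By \eqref{gapW}, it then gives $\cN_k'\leq C(|\alpha_k|+\cN_k)\cN_k$. Since $\cN_k(0)$ is negligible, \eqref{boot} follows by a continuity argument.

In case (A), let $\varepsilon_k>0$ be a negligible sequence that bounds the norms in Lemma \ref{lem-wake} for $L=3$ and $t\geq k$. Put $r:=Y-x$. Let $\chi(r)$ be a cutoff equal to $0$ for $r\leq\frac12$ and to $1$ for $r\geq1$. For $\Lambda\geq p$, define $F$ and $F_1$ by
$$
F^p:=\varepsilon_k^p+\int_{z_k}^Y\chi|n|^p\,dx,\qquad F_1^p:=\varepsilon_k^p+\int_{z_k}^Y\chi e^{-\Lambda r}|n|^p\,dx.
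$$
Both are $O(\varepsilon_k)$ at $t=k$, and $\cN_k\leq CF$. The terms in \eqref{Lp} that contain $\chi'$ are $O(\varepsilon_k^p)$. We argue as long as $F\leq k^{-7}$ and $t\leq k^3$. Note that $Y-z_k\leq Ck^3$.

By \eqref{gapW}, uniformly on $(z_k,Y)$ as $k\to\infty$,
$$
Y'-u=c(1-e^{-r})+o(1)+O(|\alpha_k|),\qquad\sigma=ce^{-r}+o(1)+O(|\alpha_k|).
$$
We estimate $E$ as in Lemma \ref{lem-wake} and fix $\Lambda$ large. This gives $F_1'\leq C|\alpha_k|F_1+C\varepsilon_k$, so that
$$
F_1\leq Ck^3\varepsilon_ke^{CS_k}.
$$
With $\vartheta:=p/(2\Lambda)$, H\"older's inequality yields
$$
\rho:=\int_{z_k}^Ye^{-r}|n|\,dx\leq C\varepsilon_k+C\|\chi^{1/p}e^{-r/2}n\|_{L^p(z_k,Y)}\leq CF_1^\vartheta F^{1-\vartheta}\leq CF_1^\vartheta.
$$

We now estimate $F$. Since $\beta>0$, \eqref{gapW} gives
$$
-\sigma\leq|\alpha_k|+CF,\qquad|u|\leq C\left(e^{-r}+|\alpha_k|e^{z_k-x}+F\right).
$$
By \eqref{Eint},
$$
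\|E\|_{L^p(z_k,Y)}\leq C\left(k^3\rho+|\alpha_k|F+k^3F^2\right).
$$
Hence \eqref{Lp} gives
$$
F'\leq C\left(|\alpha_k|+k^{-4}\right)F+Ck^3\left(k^3\varepsilon_ke^{CS_k}\right)^\vartheta.
$$
Therefore $F\leq Ck^9\varepsilon_k^\vartheta e^{CS_k}$. This closes the continuity argument and proves \eqref{boot}.
\end{proof}

We record some consequences on $[t_k,T_k]$. By \eqref{gapW},
\begin{equation}\label{zk}
z_k'=\frac12\alpha_k+\frac12\beta e^{-r_k}+O(\cN_k).
\end{equation}
In case (A), since $r_k\geq2$, this implies
\begin{equation}\label{rk2}
r_k(t)\geq\frac c2(t-k)-S_k(t).
\end{equation}
We use \eqref{rk1} for $t-k\leq4s_k/c$ and \eqref{rk2} afterwards. This shows that, in both cases,
\begin{equation}\label{small}
\int_{t_k}^{T_k}\beta e^{-r_k}\,dt=o(s_k),\qquad|z_k(t)-z_k(t_k)|\leq Cs_k.
\end{equation}

\subsection{The next front}

Let $T_k'\leq T_k$ be the first time at which $S_k=\log k$ or $t=k^3$, and put
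$$
D_k:=\ell-Z_-(T_k',z_k(T_k')).
$$

\begin{lemma}\label{lem-trigger}
{\rm (a)} In case (A), suppose that $\limsup D_k\leq0$, which holds if $\ell=\ell_*$. Then $\lambda-\ell$ is negligible, and so is $\|n\|_{L^1(Y-K\log t,Y)}$ for every $K$.

{\rm (b)} In both cases, suppose that $\ell>\ell_*$. Then $S_k(T_k)=s_k$ for all large $k$, and there are arbitrarily large $k_0$ such that
\begin{equation}\label{trigger}
D_{k_0}\geq k_0^{-4},\qquad\sup_{t\geq t_{k_0}}|\lambda-\ell|\leq\frac14D_{k_0}.
\end{equation}
\end{lemma}

\begin{proof}
Put
$$
\mu_k:=\sup_{t\geq t_k}|\lambda-\ell|+|Z_-(t_k,z_k(t_k))-\ell|+\max(D_k,0).
$$
The first two terms tend to zero. By Theorem \ref{mono}, along $z_k$ on $[t_k,T_k']$ we have $|\lambda-Z_-|\leq\mu_k$ and $\int Q_-\,dt\leq C\mu_k$. Hence \eqref{ZW} gives
\begin{equation}\label{Smu}
S_k(t)\leq\mu_k(t-t_k)+C\sqrt{\mu_k(t-t_k)},\qquad t\leq T_k'.
\end{equation}

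(a) If $\ell=\ell_*$, then $D_k\leq0$ because $Z_-\geq\ell_*$. If $\limsup D_k\leq0$, then $\mu_k\to0$, and \eqref{Smu} shows that $(T_k'-k)/\log k\to\infty$. Given $K'$ and a large $t$, take $k=\lfloor t-K'\log t\rfloor$. Then $t\leq T_k'$, and $r_k(t)\geq(cK'/2-1)\log t$ by \eqref{rk2}. Since $K'$ is arbitrary, Lemma \ref{lem-gap} gives the claim about $n$. It follows that $W_-(t,Y)-\lambda$ is negligible. By \eqref{Ric}, so are $\lambda'$ and $\lambda-\ell$.

(b) Suppose that $S_k(T_k)<s_k$ for some large $k$, so that $T_k=k^3$. The point $x:=z_k(k^3)+k$ is $O(k)$ by \eqref{small}. By \eqref{gapW}, $U(k^3,x)=\ell+o(1)$. On the other hand, \eqref{HJ} gives
$$
U(k^3,x)\leq U(k,0)+O(k^{-1})=\ell_*+o(1),
$$
a contradiction. Thus $S_k(T_k)=s_k$ and $S_k(T_k')=\log k$.

If $\limsup D_k>0$, then \eqref{trigger} holds along a subsequence. Otherwise the first two terms of $\mu_k$ are negligible. This follows from part (a) and Lemma \ref{lem-wake} in case (A), and from \eqref{data} in case (B). But \eqref{Smu} at $t=T_k'\leq k^3$ forces $\mu_k\geq2k^{-4}$. Hence \eqref{trigger} holds for all large $k_0$.
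\end{proof}

\begin{proposition}\label{prop-next}
If $\ell>\ell_*$, there is a front $X$ with forward level $\ell$ such that $Y-X\to\infty$. Moreover, with $\alpha:=\lambda-W_-(t,X)$, we have, uniformly for $X\leq x\leq Y$,
\begin{equation}\label{gapfinal}
W_--\lambda=-\alpha e^{X-x}+O(t^{-\infty}),\qquad W_+-\lambda=\beta e^{x-Y}+O(t^{-\infty}).
\end{equation}
\end{proposition}

\begin{proof}
Take any sufficiently large $k_0$ satisfying \eqref{trigger}. For $j\leq k$ and $t_k\leq t\leq T_j$, \eqref{gapW} gives
\begin{equation}\label{alphas}
\alpha_k=\alpha_je^{z_j-z_k}+O(\cN_j).
\end{equation}
In particular, $S_{k+1}(T_k)\leq s_k+O(k^{-\infty})<s_{k+1}$. So $T_k$ is increasing. Also $T_k-t_k\geq s_k/C\to\infty$, because the $\alpha_k$ are uniformly bounded.

Put $\tau_{k_0}:=T_{k_0}'$ and $\tau_k:=T_{k-1}$ for $k>k_0$. Define
$$
\tilde X(t):=z_k(t)\quad\mbox{for }\tau_k\leq t<\tau_{k+1},\qquad D(t):=\ell-Z_-(t,\tilde X(t)).
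$$
At time $T_k$ the curve $\tilde X$ jumps by $d_k:=z_{k+1}(T_k)-z_k(T_k)\geq0$. We claim that
\begin{equation}\label{dk}
d_k\leq\delta_k:=e^{-s_k/4}+Ck^3e^{Cs_k}\sup_{[t_k,T_k]}\cN_k,\qquad k\geq k_0.
\end{equation}
The sequence $\delta_k$ is negligible and does not depend on $k_0$.

We argue by induction. Assume \eqref{dk} for all indices smaller than $k$. By Theorem \ref{mono}, $dD\geq\gamma Q_-\,dt$ between the jumps. By \eqref{ZHolder}, the jumps reduce $D$ by at most $C\sum_{j\geq k_0}\delta_j^\kappa\leq k_0^{-4}/2$ in total. Hence
\begin{equation}\label{Dlow}
D(t)\geq\frac12D_{k_0}\qquad\mbox{on }[\tau_{k_0},T_k).
\end{equation}
On $[\tau_j,\tau_{j+1})$ with $j\leq k$, estimates \eqref{ZW}, \eqref{trigger}, and \eqref{Dlow} give $\alpha_j\geq D/2-CQ_-^{1/2}$. So the negative part of $\alpha_j$ satisfies
$$
(\alpha_j)^-\leq C\,\frac{Q_-}{D}.
$$
Integrating $dD/D$ and using $k_0^{-4}/2\leq D\leq C$, we find
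$$
\sum_{j=k_0}^k\int_{\tau_j}^{\tau_{j+1}}(\alpha_j)^-\,dt\leq C\log k_0.
$$
Before time $\tau_{k_0}$ we have $\int|\alpha_{k_0}|\,dt\leq\log k_0$. By \eqref{alphas} and the convergence of $\sum_jj^3\sup\cN_j$, it follows that $\int_{t_k}^{T_k}(\alpha_k)^-\,dt\leq C\log k_0$. Since $S_k(T_k)=s_k$, we conclude that
\begin{equation}\label{net}
\int_{t_{k+1}}^{T_k}\alpha_k\,dt\geq s_k-C\log k=(1-o(1))s_k.
\end{equation}

By \eqref{gapW}, the function $y:=e^{z_{k+1}-z_k}-1$ satisfies
$$
y'=\frac12\left(\beta e^{-r_{k+1}}-\alpha_k\right)y+(1+y)\,O(\cN_k),\qquad0\leq y(t_{k+1})\leq C.
$$
The argument for \eqref{small} applies to $z_{k+1}$ on $[t_{k+1},T_k]$ and gives $\int\beta e^{-r_{k+1}}\,dt=o(s_k)$. Together with \eqref{net} and $\int|\alpha_k|\,dt\leq s_k$, this yields $d_k\leq y(T_k)\leq\delta_k$. The claim \eqref{dk} is proved.

Since $T_k\leq k^3$, a sequence that is negligible in $k$ is negligible in $t$ on $[\tau_k,\tau_{k+1})$. Therefore
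$$
X(t):=\tilde X(t)+\sum_{T_k>t}d_k
$$
is a Lipschitz curve at negligible distance from $\tilde X$, and $X'=u(t,\tilde X)$. By the H\"older continuity of $u$, it is an almost characteristic. Formulas \eqref{gapfinal} follow from \eqref{gapW}. In case (A), \eqref{rk1} and $\tau_k-k\to\infty$ give $Y-X\to\infty$. Thus $W_+(t,X)\to\ell$, which means that $\ell_+=\ell$ in Lemma \ref{lem-limit}. Finally, $\ell_-\leq\ell-D_{k_0}/2$ by \eqref{Dlow}. So $X$ is a front.
\end{proof}

\section{Long-time behavior}\label{sec5}

\subsection{Proof of Theorem \ref{main}}

We describe the region $x>0$. The region $x<0$ is treated by symmetry.

\medskip
{\em The train.} Apply Proposition \ref{prop-next} first in case (B), and then repeatedly in case (A). We obtain fronts $X_1>X_2>\dots$ with rear levels $\ell_j\geq\ell_*$, speeds $c_j=(\ell_{j-1}-\ell_j)/2>0$, and functions $\lambda_j\to\ell_j$ solving \eqref{Ric}. Put $\lambda_0:=\ell_0$. The construction stops at an index $J\geq0$ if and only if $\ell_J=\ell_*$. The speeds are nonincreasing, and $2\sum c_j\leq\ell_0-\ell_*$. If $\int_a^\infty u_0\,dx>0$, then $\ell_*\leq U(0,a)<\ell_0$, so there is at least one front.

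\medskip
{\em The speeds are distinct.} Let $R_j:=X_j-X_{j+1}\to\infty$. Put $R_0:=\infty$, and $R_J:=\infty$ if the construction stops. By \eqref{gapfinal}, and by Lemma \ref{lem-trigger}(a) for $j=J$,
\begin{equation}\label{Wfront}
\begin{aligned}
W_+(t,X_j)&=\lambda_{j-1}+O(e^{-R_{j-1}})+O(t^{-\infty}),\\
W_-(t,X_j)&=\lambda_j-(2c_{j+1}+o(1))e^{-R_j}+O(t^{-\infty}),
\end{aligned}
\end{equation}
where a term containing $e^{-\infty}$ is zero. Equation \eqref{Ric} becomes
$$
\lambda_j'=-(4\kappa c_jc_{j+1}+o(1))e^{-R_j}+O(t^{-\infty}).
$$
Since $\lambda_j$ converges, $e^{-R_j}$ is integrable in time, and $\lambda_j\geq\ell_j-O(t^{-\infty})$. Moreover, $\lambda_j-\ell_j$ is negligible if $c_j>c_{j+1}$, if $j=0$, or if $j=J$. By \eqref{Wfront},
\begin{equation}\label{speed}
2X_j'=\lambda_{j-1}-\lambda_j+O(e^{-R_{j-1}}+e^{-R_j})+O(t^{-\infty}).
\end{equation}

Suppose that $c_i=\dots=c_l$ with $i<l$ is a maximal block of equal speeds. Such a block is finite because $\sum c_j<\infty$. Then $\lambda_{i-1}-\ell_{i-1}$ and $\lambda_l-\ell_l$ are negligible. Up to integrable terms, \eqref{speed} gives
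$$
2(X_i-X_l)'=-(\lambda_i-\ell_i)-(\lambda_{l-1}-\ell_{l-1}).
$$
The right side is at most $O(t^{-\infty})$. So $X_i-X_l$ is bounded from above, which contradicts $R_i\to\infty$. Hence the speeds are distinct, all $\lambda_j-\ell_j$ are negligible, and \eqref{speed} gives
$$
X_j(t)=c_jt+y_j+O(t^{-\infty}).
$$

\medskip
{\em Proof of \eqref{res1}.} On $[X_{j+1},X_j]$, formulas \eqref{gapfinal} and \eqref{Wfront} give
$$
u=c_{j+1}e^{X_{j+1}-x}+c_je^{x-X_j}+O(t^{-\infty}).
$$
The same formula without the second term holds on $[X_1,\infty)$. If the train is infinite, then $c_j\to0$, and this proves \eqref{res1} for $x\geq\varepsilon t$.

Suppose that the construction stops at $J\geq1$, and fix $K$. By Lemma \ref{lem-trigger}(a) and \eqref{W}, on $[X_J-2K\log t,X_J]$ both $u$ and $U-\ell_*$ equal $c_Je^{x-X_J}+O(t^{-\infty})$. Now let $\varepsilon t-1\leq x\leq X_J(t)-K\log t$. Choose $t'\leq t$ with $X_J(t')=x+K\log t$, and note that $t'$ is comparable to $t$. Then
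$$
\ell_*\leq U(t,x)\leq U(t',x)\leq\ell_*+Ct^{-K}.
$$
Interpolation with the H\"older bound on $u=U_x$ gives \eqref{res1}, since $K$ is arbitrary. If $J=0$, we use instead $\ell_0\leq U(t,x)\leq U(0,x)=\ell_0+O(x^{-\infty})$.

\medskip
{\em Proof of \eqref{res2}.} The preceding formulas also show that, for almost every $\xi>0$,
\begin{equation}\label{stair}
U(0,\xi T)-U(T,\xi T)\to2\sum_{c_j>\xi}c_j\qquad\mbox{as }T\to\infty.
\end{equation}
In addition, $U(T,x)-\ell_0=O(x^{-\infty})$ uniformly for $x\geq CT$. This has just been seen if $J=0$. Otherwise, in case (B) we have $X_1(T_k)=k+O(s_k)$ by \eqref{small}, so $T_k/k\to1/c_1$. Thus $T\leq T_k$ for large $k\geq2c_1T$, and the bound follows from Lemma \ref{lem-gap} and \eqref{gapW} at $x\in[2k,2k+2]$.

Since $\int_\R(u^2/2+P)\,dx=\|u\|_b^2$, definition \eqref{UM}, the limit \eqref{stair}, and its mirror image give
$$
\frac1T\int_0^T\|u\|_b^2\,dt=\frac1T\int_\R\left[U(0,x)-U(T,x)\right]dx\to2\sum_jc_j^2.
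$$
The sum now includes the antipeakons. The inner product associated with $\|\cdot\|_b$ satisfies
$$
\langle u,\phi(\cdot-a)\rangle_b=(b-1)\int_\R u\,\phi(\cdot-a)\,dx+(3-b)u(t,a),\qquad\|\phi\|_b^2=2.
$$
Hence both $\langle u,u_\varepsilon\rangle_b$ and $\|u_\varepsilon\|_b^2$ tend to $2\sum_{|c_j|>\varepsilon}c_j^2$. Expanding the square gives \eqref{res2}. \qed

\subsection{Proof of Theorem \ref{stab}}

Take $\varepsilon_0\leq1$, so that the constants in case (B) are uniform. We have $\ell_0=2+O(\varepsilon_0)$ and $M\geq-C\varepsilon_0$. Also $Z_-(0,x)\leq C\varepsilon_0$ for $x\leq0$, and $\|M_0-\ell_0\|_{L^p(0,\infty)}\leq C\varepsilon_0$. The first assertion of Lemma \ref{lem-trigger}(b) holds uniformly as well, since \eqref{HJ} can be applied with $(t_0,x_0)=(0,-k)$.

We use the following observation. Suppose that, at some time and for some point $a$,
\begin{equation}\label{obs}
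Z_-\leq\eta\ \mbox{ on }(-\infty,a],\qquad\|M-\ell_0\|_{L^p(a,\infty)}\leq\eta.
\end{equation}
Since $g>0$ and $M\geq-C\varepsilon_0$, the function $M$ is then close to $2\cdot1_{x>a}$ in $L^1$ on every unit interval. By \eqref{W}, $\|u-\phi(\cdot-a)\|_{L^\infty}\leq C(\eta+\varepsilon_0)$.

Fix $\eta>0$. We choose $k_0$ large, and then $\varepsilon_0$ small depending on $k_0$. Let $z$ be the characteristic issued from $(0,0)$. Every point to the left of $z$ lies on a characteristic that starts from some $x\leq0$. So Theorem \ref{mono} gives $Z_-\leq C\varepsilon_0$ there. The estimate \eqref{crude} applies equally to $z$. Therefore \eqref{obs} holds for $t\leq k_0^3$ with $a=z(t)$ and with $\eta$ replaced by a quantity that tends to zero with $\varepsilon_0$.

On this time interval, as $\varepsilon_0\to0$, we thus have
$$
z(t)\to t,\qquad e^{z_{k_0}(t)}\to e^{k_0}+e^t-1,\qquad S_{k_0}(t)-2(z_{k_0}(t)-k_0)\to0.
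$$
It follows that $z_{k_0}-z\leq2k_0^{-1/2}$ at time $T_{k_0}'$. By \eqref{ZHolder}, at this time
$$
Z_-\leq C\varepsilon_0+Ck_0^{-\kappa/2}\leq\frac\eta2\qquad\mbox{on }(-\infty,z_{k_0}].
$$
In particular $D_{k_0}\geq1$, and we can use this $k_0$ in Proposition \ref{prop-next}.

Between the jumps of $\tilde X$, the supremum of $Z_-$ over $(-\infty,\tilde X]$ does not increase, by Theorem \ref{mono}. At the jumps it increases by at most $C\sum_{k\geq k_0}\delta_k^\kappa\leq\eta/2$ in total. Together with Lemma \ref{lem-gap}, this gives \eqref{obs} with $a=\tilde X(t)$ for all $t\geq T_{k_0}'$. The $L^\infty$ estimate follows.

Finally, $-C\varepsilon_0\leq\ell_*\leq\ell_1\leq\eta$. Hence $c_1=(\ell_0-\ell_1)/2$ is close to $1$. The other positive speeds add up to at most $(\ell_1-\ell_*)/2$. By symmetry, the absolute values of the negative speeds add up to at most $-\ell_*/2$. \qed

\appendix

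\section{Existence of dissipative solutions}\label{AppA}

We use Lagrangian variables in which wave breaking is a regular event, in the spirit of \cite{BC,HR}. Let $R$ exceed by $1$ the bound on $|U|+|u|$ in Lemma \ref{lem-bounds}, and let $[\,\cdot\,]$ denote truncation to $[-R,R]$. Given continuous functions $a_\pm(t,s)$ on $[0,\infty)\times\R$, put
$$
U:=\frac12\left(e^qa_++e^{-q}a_-\right),\qquad u:=\frac12\left(e^qa_+-e^{-q}a_-\right).
$$
For each label $s$, solve
$$
q_t=[u],\qquad\xi_t=\kappa([U]\xi-\eta),\qquad\eta_t=\kappa\left(([U]^2-[u]^2)\xi-[U]\eta\right),
$$
with $(q,\xi,\eta)=(s,1,M_0(s))$ at $t=0$. Put $H:=\xi^p$ and $\nu:=\eta\xi^{p-1}$ before the first zero of $\xi$, and $H:=\nu:=0$ afterwards. This zero is simple, since $(\xi,\eta)$ is a nontrivial solution of a linear system. So $H$ and $\nu$ depend continuously on $a_\pm$. Define
$$
\tilde a_+:=\int_s^\infty e^{-q}\nu\,ds',\qquad\tilde a_-:=\int_{-\infty}^se^q\nu\,ds'.
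$$

We have $|q-s|\leq Rt$ and $|\xi|+|\eta|\leq Ce^{Ct}$. Hence, on bounded time intervals, the functions $e^{\pm s}\tilde a_\pm$ are bounded, Lipschitz in $s$, and H\"older continuous in $t$, with constants independent of $a_\pm$ and $s$. The Schauder--Tychonoff theorem, in the topology of locally uniform convergence, gives a fixed point $\tilde a_\pm=a_\pm$.

At $t=0$ the truncations are inactive, and this remains true on a maximal interval $[0,T_*]$ with $T_*>0$. On this interval,
$$
u_s=Uq_s-\nu,\qquad U_s=uq_s,\qquad H_t=UH-\nu.
$$
Thus $q_s$ and $H$ solve the same linear equation in $t$, and $q_s=H$. So $q(t,\cdot)$ is nondecreasing and onto, and $u$ and $U$ are constant on the intervals that it collapses. They therefore define continuous functions of $(t,x)$. For almost every $x$, these satisfy $U_x=u$ and $U-u_x=M:=\eta/\xi$.

Before the first zero of $\xi$, a direct computation gives
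$$
M_t=\kappa(u_x^2-u^2),\qquad\nu_t=\left(Uu_x-\kappa u^2-(1-\kappa)u_x^2\right)H,
$$
where the derivatives are taken at fixed $s$. The first identity bounds $u_x$ from above on bounded time intervals. In the second, $\nu$ and $u_xH=UH-\nu$ are bounded. So $\int u_x^2H\,dt$ is bounded uniformly in $s$, which gives the $L^2$ condition of Definition \ref{def-diss}.

Since $M\,dx=\nu\,ds$, the second identity is the weak form of \eqref{Meq}. Convolving \eqref{Meq} with $\phi/2$ gives $U_t=-(u^2/2+P)$, and hence \eqref{weak}. The proof of Lemma \ref{lem-bounds} now applies on $[0,T_*]$ and gives $|U|+|u|\leq R-1$. Since $U$ and $u$ are continuous in $t$ uniformly in $s$, we conclude that $T_*=\infty$.

\end{document}
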